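\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\ep{\varepsilon}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[TRIANGLE-FREE GRAPHS AT THE CRITICAL DENSITY]{LARGE DEVIATIONS AND GIBBS CONDITIONING FOR TRIANGLE-FREE GRAPHS AT THE CRITICAL DENSITY.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, for every $c>0$, the logarithmic asymptotics of the probability that $G(n,c/\sqrt n)$ is triangle-free, and we identify the limit of the conditioned graph. There is exactly one phase transition, and it is of first order. The proof relies on a variational formula for lower tails which holds in the whole critical window, and which also covers strictly $2$-balanced graphs and arithmetic progressions.
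\end{abstract}

\maketitle

\section{\bf Introduction}

Let $G(n,p)$ be the random graph on $n$ vertices whose edges are present independently with probability $p$, and let $A$ be the event that it has no triangle. How small is $\P(A)$, and what does the graph look like given $A$? These questions go back to Erd\H os, Kleitman and Rothschild \cite{EKR} for $p=1/2$.

For $p\ll n^{-1/2}$ the triangles behave like a Poisson process and $\log \P(A)\sim -n^3p^3/6$ (Janson, \L uczak and Ruci\'nski \cite{JLR}). For $n^{-1/2}\ll p\ll1$ the conditioned graph is almost bipartite and $\log\P(A)\sim-n^2p/4$ (\L uczak \cite{Lu}; see \cite{BMS,ST} for other graphs and \cite{KS} for lower tails).

The critical window $p=c/\sqrt n$ lies between these regimes. Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS1} found the asymptotics of $\log\P(A)$ for small $c$, and showed that a phase transition must occur somewhere. In \cite{JPPS2} they treat general hypergraphs below the uniqueness threshold of a hard-core model on a hypertree, which for triangles is $c=\sqrt{e/2}\approx1.17$. To our knowledge the rate for larger $c$, and the position, number and order of the transitions, have remained open. We shall prove that for every $c>0$
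\begin{equation}\label{main}
\lim_{n\to\infty}\frac{-\log\P(A)}{n^{3/2}}=\min_{a,b\ge0}\Big\{\frac c4\,h\Big(\frac ac\Big)+\frac c4\,h\Big(\frac bc\Big)+\frac{a^3+3ab^2}{24}\Big\},
\end{equation}
where $h(x)=x\log x-x+1$. There is a single transition, at $c^*\approx4.34$. There the conditioned graph jumps from quasirandom to very nearly bipartite.

Our strategy resembles in outline the one used by Cattiaux and Gozlan \cite{CG} for Gibbs conditioning on thin sets. The constraint is enlarged, and the probability of the enlargement is bounded from below by a non asymptotic change of measure. This bound is then compared with a decomposition of the entropy of the conditional law, in the manner of Csisz\'ar \cite{Cs}. When the two match, the conditional law is forced towards the minimizers.

In \cite{CG} the constraint is convex and the new measure is a product. Here the constraint is not convex, and the product measure with the correct edge densities still creates of order $n^{3/2}$ triangles. Both halves of the argument thus require a correction of leading order, which turns out to be the entropy of a Poisson law.

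\smallskip
Section \ref{Not} contains the notation and the general result (Theorem \ref{gen}).

The upper bound is proved in Section \ref{Up}. We remove correlations by conditioning on a small random sample, an idea taken from Kozma and Samotij \cite{KS}. At the critical density it cannot be applied to the edges of the hypergraph, but it does apply to the leaves of its stars. The Poisson term then comes from the chain rule in a random order, a device due to Radhakrishnan \cite{Ra}.

The lower bound is proved in Section \ref{Low}. The new measure is a reweighted form of the R\"odl nibble \cite{Ro,Kim}.

Section \ref{Ex} gives examples. For subgraph counts we get a graphon formula of the kind found by Chatterjee and Varadhan \cite{CV} for dense graphs, with a conditional principle.

In Section \ref{Tri} we solve the variational problem for triangle-free graphs and deduce \eqref{main}.

\section{\bf Notation and the general result.}\label{Not}

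Fix $k\ge3$. We consider a set $V$ of size $N$, a family $\cE$ of $k$-subsets of $V$, called edges, and $p\in(0,1)$. All three depend on an index $n\to\infty$. Let $P$ be the law on $\{0,1\}^V$ under which the coordinates $X_v$ are i.i.d. Bernoulli$(p)$. For $x\in[0,1]^V$ and $A\subseteq V$ put
$$x_A=\prod_{v\in A}x_v,\qquad T(x)=\sum_{e\in\cE}x_e .$$
Thus $T(X)$ counts the occupied edges. The restriction of $X$ to $S$ is written $X|_S$.

Let $\Delta_j$ be the largest number of edges containing a given $j$-set, and put $\delta_j=\Delta_jp^{k-j}$, so that $\delta_k\le1$. Let $\Gamma$ be the maximum, over $u\ne v$, of the number of $(k-1)$-sets $B$ such that $B\cup\{u\}$ and $B\cup\{v\}$ are both edges. We always assume that, for some constant $C$,
\begin{equation}\label{hyp}
p\to0,\quad Np\to\infty,\quad \delta_1\le C,\quad \delta_j\to0\ \ (2\le j\le k-1),\quad \Gamma p^{k-1}\to0 .
\end{equation}
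In particular $|\cE|p^k\le CNp$.

We recall some facts on relative entropy. For an event $A$ with $P(A)>0$ and any law $\nu$,
\begin{equation}\label{ent}
H\big(P(\cdot\mid A)\mid P\big)=-\log P(A),\qquad -\nu(A)\log P(A)\le H(\nu\mid P)+\log2 .
\end{equation}
The inequality follows by restricting both laws to $\{A,A^c\}$. It plays the role of \cite[Proposition 4.1]{CG}. If the coordinates are revealed in some order, and $\pi_v$ is the conditional $\nu$-probability of $X_v=1$ given the earlier ones, the chain rule reads
\begin{equation}\label{chain}
H(\nu\mid P)=\sum_v\E_\nu\Big[p\,h\Big(\frac{\pi_v}p\Big)+(1-p)\,h\Big(\frac{1-\pi_v}{1-p}\Big)\Big].
\end{equation}

For $q\in[0,p]^V$ and $t,s\ge0$ define
$$I(q)=\sum_vp\,h(q_v/p),\qquad \Pi(t,s)=\sup_{\beta\ge0}\{(1-e^{-\beta})t-\beta s\}.$$
Then $\Pi(t,s)=t\,h(s/t)$ if $s<t$, and $\Pi(t,s)=0$ otherwise. This is the cost for a Poisson variable of mean $t$ to be at most $s$. The function $\Pi$ is continuous and homogeneous of degree one, and $\Pi(t,0)=t$.

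\begin{theorem}\label{gen}
Assume \eqref{hyp}. For any sequence $s=s_n\ge0$,
$$-\log P(T(X)\le s)=\Phi(s)+o(Np),\qquad \Phi(s):=\min_{q\in[0,p]^V}\{I(q)+\Pi(T(q),s)\}.$$
\end{theorem}

No smallness condition is imposed on $C$. The proof occupies Sections \ref{Up} and \ref{Low}. We begin with two elementary lemmas. The first one bounds the effect of an enlargement.

\begin{lemma}\label{enl}
For fixed $0<\ep<1$,
$$\log P(T\le s+\ep Np)\le\log P(T\le s)+\big(\ep\log(2e/\ep)+o(1)\big)Np .$$
\end{lemma}

\begin{proof}
Let $d=\lceil\ep Np\rceil$. A configuration of the larger event is brought into the smaller one by switching off at most $d$ coordinates. For large $n$, the ratio of the two probabilities is thus at most
$$\sum_{j\le d}\binom Nj\Big(\frac p{1-p}\Big)^j\le\sum_{j\le d}\frac{(2Np)^j}{j!}\le\Big(\frac{2eNp}d\Big)^d.\qedhere$$
\end{proof}

An \emph{$\ell$-star} with centre $v$ is a tuple $(e_1,\dots,e_\ell)$ of edges through $v$ such that the sets $e_i\setminus v$ are pairwise disjoint. Their union $L$ is the \emph{leaf set}. For $A\ni v$, the star is \emph{clean for $A$} if $L\cap A=\emptyset$ and every edge contained in $(A\setminus v)\cup L$ is contained in $A\setminus v$.

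\begin{lemma}\label{count}
Fix $\ell\ge1$ and put $r=\ell(k-1)$. The following estimates are uniform in $v$, in $D$, and in sets $A\ni v$ of bounded size.
\begin{enumerate}
\item The sum of $p^{|e_1\cup\dots\cup e_\ell|-1}$ over the $\ell$-tuples of distinct edges through $v$ which are not stars is $o(1)$.
\item For $D\ne\emptyset$, let $d(D)$ be $p^{r+1-|D|}$ times the number of $\ell$-stars, with any centre, whose leaf set contains $D$. Then $d(D)=O(1)$, and $d(D)=o(1)$ if $|D|\ge2$.
\item All but $o(p^{-r})$ of the $\ell$-tuples of edges through $v$ are stars which are clean for $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After reordering, $2\le|e_1\cap e_2|\le k-1$. Choose the edges in turn. An edge having $j$ vertices among those already chosen contributes a factor $O(\delta_j)$. All these factors are bounded, and that of $e_2$ tends to $0$.

(2) There are $O(1)$ ways to distribute $D$ among the edges. Let $e_i$ receive $j_i\le k-1$ vertices, where after relabelling $j_1$ is the largest. Choose $e_1$, then the centre in $e_1$, then the other edges. The contribution to $d(D)$ is at most $k\,\delta_{j_1}\prod_{i\ge2}\delta_{j_i+1}$, which is bounded. If $|D|\ge2$, then either $j_1\ge2$, or $j_i=1$ for some $i\ge2$. In both cases one factor tends to $0$.

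(3) The tuples which are not stars, or which meet $A\setminus v$, number $O(\Delta_2\Delta_1^{\ell-1})=o(p^{-r})$. For any other star which is not clean, there is an edge $f$ with $j_0\le k-1$ vertices in $A\setminus v$ and $j_i$ vertices in $e_i\setminus v$, where $\sum_{i\ge0}j_i=k$.

If $j_0\ge1$, choose $f$ first and then the $e_i$. This gives $O(p^{-r}\delta_{j_0}\prod_{i\ge1}\delta_{j_i+1})$ stars. That is $o(p^{-r})$, unless $j_0=1$ and some $j_i$ equals $k-1$. In this last case the count is $O(\Gamma\Delta_1^{\ell-1})=o(p^{-r})$.

If $j_0=0$, let $j_1$ be the largest $j_i$. Choose $e_1$, then $f$, then the other edges. This gives $O(p^{-r}\delta_1\delta_{j_1}\prod_{i\ge2}\delta_{j_i+1})$ stars, which is $o(p^{-r})$ as in (2).
\end{proof}

Finally, by Taylor's formula, for integers $Y\ge0$, $J\ge1$ and for $z\in[0,1]$,
\begin{equation}\label{bonf}
\Big|(1-z)^Y-\sum_{\ell<J}\frac{(-z)^\ell}{\ell!}(Y)_\ell\Big|\le\frac{(Y)_J}{J!},\qquad (Y)_\ell:=Y(Y-1)\cdots(Y-\ell+1).
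\end{equation}

\section{\bf The entropy of the conditional law.}\label{Up}

In this section $X$ has law $\mu=P(\cdot\mid T\le s)$. The event is decreasing, so the conditional probability of $X_v=1$ given all other coordinates is $p$ or $0$. Hence
\begin{equation}\label{dom}
\E[X_A\mid X|_S]\le p^{|A|}\qquad\text{whenever }A\cap S=\emptyset .
\end{equation}

Fix an integer $M$. Let $R_1,\dots,R_{M+1}$ be independent random subsets of $V$, independent of $X$, each containing every point independently with probability $M^{-2}$. Put $S_i=R_1\cup\dots\cup R_i$ and
$$\mathcal F_i^v=\sigma(R_1,\dots,R_{M+1},X|_{S_i\setminus v}),\qquad q^i_v=\E[X_v\mid\mathcal F_i^v].$$
For each $v$, $(q_v^i)_i$ is a martingale with values in $[0,p]$. Its increments are orthogonal, so there is a deterministic $i\in\{1,\dots,M\}$ such that
\begin{equation}\label{pig}
\sum_v\E(q_v^{i+1}-q_v^i)^2\le Np^2/M .
\end{equation}
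For this $i$ set $S=S_i$, $Q=q^i$ and $\cG=\sigma(R_1,\dots,R_i,X|_S)$. Then $Q$ is $\cG$-measurable, $Q_v=\E[X_v\mid\cG]$ for $v\notin S$, and $\E|S|\le N/M$.

\begin{proposition}\label{upper}
There are numbers $\ep_M\to0$ such that, for every $M$ and all large $n$,
$$-\log P(T\le s)\ge\E\big[I(Q)+\Pi(T(Q),s)\big]-\ep_MNp .$$
\end{proposition}

This gives one half of Theorem \ref{gen}. We first show that, given $\cG$, the leaves of a typical star are almost independent.

\begin{lemma}\label{fact}
For every $\ell\ge1$ there is a constant $K_\ell$, independent of $M$, such that
$$\limsup_{n\to\infty}\frac1N\,\E\sum\big|\E[X_L\mid\cG]-Q_L\big|\le\frac{K_\ell}{\sqrt M},$$
where the sum is over all $\ell$-stars whose leaf set $L$ is disjoint from $S$.
\end{lemma}

\begin{proof}
Let $r$ and $d(\cdot)$ be as in Lemma \ref{count}. If $L=\{u_1,\dots,u_r\}$ avoids $S$, then
$$\E[X_L\mid\cG]-Q_L=\sum_{j=2}^r\Cov(X_{u_j},X_{\{u_1,\dots,u_{j-1}\}}\mid\cG)\,Q_{\{u_{j+1},\dots,u_r\}} .$$
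Since $Q\le p$, the sum in the statement is at most $p^{-1}\sum_uZ_u$, where
$$Z_u=\sum_{B\ne\emptyset,\ u\notin B}d(B\cup u)\,\sigma_B\Cov(X_u,X_B\mid\cG).$$
Here $\sigma_B$ is the sign of the covariance if $B\cup u$ avoids $S$, and $\sigma_B=0$ otherwise. Introduce
$$\Psi_u=\sum_{B\ne\emptyset,\ u\notin B}d(B\cup u)\,\sigma_BX_B\,M^{2|B|}\one_{B\subseteq R_{i+1}} .$$
As $R_{i+1}$ is independent of $(X,R_1,\dots,R_i)$, we have $\E Z_u=\E[(X_u-q_u^i)\Psi_u]$. Moreover $\Psi_u$ vanishes when $u\in S$, so it is $\mathcal F_{i+1}^u$-measurable. Therefore
$$\E Z_u=\E[(q_u^{i+1}-q_u^i)\Psi_u].$$
By \eqref{dom},
$$\E\Psi_u^2\le\sum_{B,B'}d(B\cup u)\,d(B'\cup u)\,p^{|B\cup B'|}M^{2|B\cap B'|}.$$
For any $D\not\ni u$, the definition of $d$ gives
$$\sum_{B\supseteq D,\ u\notin B}d(B\cup u)\,p^{|B\setminus D|}\le2^rd(D\cup u).$$
With $D=\emptyset$, this shows that disjoint pairs $B,B'$ contribute at most $4^rd(\{u\})^2$. With $D=B\cap B'\neq\emptyset$ and Lemma \ref{count}(2), it shows that the other pairs contribute $o(1)$, since $M$ is fixed. So $\E\Psi_u^2\le K_\ell^2+o(1)$ uniformly in $u$. The Cauchy--Schwarz inequality and \eqref{pig} now give $\sum_u\E Z_u\le(K_\ell+o(1))Np/\sqrt M$.
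\end{proof}

Let $(U_v)_{v\in V}$ be i.i.d. uniform on $[0,1]$ and independent of everything else. Define
$$Y_v(t)=\sum_{e\ni v,\ e\cap S=\emptyset}\ \prod_{u\in e\setminus v}X_u\one_{U_u<t},\qquad \lambda_v=\sum_{e\ni v,\ e\cap S=\emptyset}Q_{e\setminus v}\le C,$$
$$\omega_v=\sup_{t,z\in[0,1]}\Big|\E\big[(1-z)^{Y_v(t)}\mid\cG\big]-e^{-zt^{k-1}\lambda_v}\Big| .$$

\begin{lemma}\label{pois}
$\lim_{M\to\infty}\limsup_{n\to\infty}N^{-1}\sum_v\E\,\omega_v=0$.
\end{lemma}

\begin{proof}
Below, $\sum^\ell$ runs over the $\ell$-stars with centre $v$ whose edges avoid $S$. By \eqref{dom} and Lemma \ref{count}(1) and (3),
$$\E[(Y_v(t))_\ell\mid\cG]=t^{\ell(k-1)}{\sum}^\ell\,\E[X_L\mid\cG]+o(1),\qquad\lambda_v^\ell={\sum}^\ell\,Q_L+o(1).$$
Both quantities are at most $C^\ell+o(1)$. Using \eqref{bonf} and the Taylor expansion of the exponential, we get for each fixed $J$
$$\omega_v\le\sum_{1\le\ell<J}{\sum}^\ell\,\big|\E[X_L\mid\cG]-Q_L\big|+\frac{2C^J}{J!}+o(1).$$
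Apply Lemma \ref{fact}, and let $n$, $M$, $J$ go to infinity in this order.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $H_\cG$ be the relative entropy of the conditional law of $X|_{V\setminus S}$ given $\cG$, with respect to the Bernoulli$(p)$ product law. By \eqref{ent} and the chain rule, $-\log P(T\le s)\ge\E H_\cG$.

We work on an atom of $\cG$ and reveal the coordinates of $V\setminus S$ by increasing $U_v$. Let $\pi_v$ be the conditional probability of $X_v=1$ given $\cG$, $U$ and the earlier coordinates. Put $Y_v=Y_v(U_v)$, which is a function of the same data. Each occupied edge avoiding $S$ has one last vertex, so $\sum_{v\notin S}X_vY_v\le s$. By \eqref{chain}, for every $\beta\ge0$,
$$H_\cG+\beta s\ge\sum_{v\notin S}\E[p\,h(\pi_v/p)+\beta\pi_vY_v\mid\cG].$$
Let $z=1-e^{-\beta}$. If $Q_v>0$, use the inequality $p\,h(x/p)\ge xf-pe^f+p$ with $f=\log(Q_v/p)+zU_v^{k-1}\lambda_v-\beta Y_v$. It yields
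$$p\,h(\pi_v/p)+\beta\pi_vY_v\ge\pi_v\Big(\log\frac{Q_v}p+zU_v^{k-1}\lambda_v\Big)-Q_ve^{zU_v^{k-1}\lambda_v}(1-z)^{Y_v}+p .$$
Now $\E[\pi_v\mid\cG,U_v]=Q_v$, and $Y_v(t)$ does not involve $U_v$. Hence
$$\E[p\,h(\pi_v/p)+\beta\pi_vY_v\mid\cG]\ge p\,h(Q_v/p)+\frac zkQ_v\lambda_v-pe^C\omega_v .$$
This also holds if $Q_v=0$, because then $\pi_v=0$.

We sum over $v\notin S$. The points of $S$ contribute at most $p|S|$ to $I(Q)$, and $\frac1k\sum_{v\notin S}Q_v\lambda_v\ge T(Q)-Cp|S|$. Optimizing in $\beta$, we obtain
$$H_\cG\ge I(Q)+\Pi(T(Q),s)-(1+C)p|S|-pe^C\sum_v\omega_v .$$
It remains to take expectations and to use Lemma \ref{pois}.
\end{proof}

\section{\bf The change of measure.}\label{Low}

Fix again an integer $M$. A random choice shows that $V$ can be split into layers $V_1,\dots,V_M$ so that at most $k^2|\cE|/M$ edges have two vertices in a common layer. Let $\cE'$ consist of the other edges. Put $T'(x)=\sum_{e\in\cE'}x_e$, and write $T'(A)$ for the number of edges of $\cE'$ inside $A$. Let $\cE_v$ be the set of edges of $\cE'$ whose highest vertex is $v$.

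Given $q\in[0,p]^V$ and $z\in[0,1)$, we set in this section
$$Y_v=\sum_{e\in\cE_v}X_{e\setminus v},\qquad\lambda_v=\sum_{e\in\cE_v}q_{e\setminus v}\le C,\qquad\pi_v=q_v\,e^{z\lambda_v}(1-z)^{Y_v}.$$
Then $\pi_v\le e^Cq_v<1$ for large $n$. We define a law $\nu$ layer by layer: given the lower layers, the $X_v$, $v\in V_i$, are independent Bernoulli$(\pi_v)$. In particular
\begin{equation}\label{dom2}
\E_\nu X_A\le(e^Cp)^{|A|}\qquad\text{for all }A\subseteq V.
\end{equation}

\begin{lemma}\label{corr}
Uniformly in $q$, $z$ and in sets $A$ of bounded size,
$$\E_\nu X_A=q_A(1-z)^{T'(A)}+o(p^{|A|}).$$
\end{lemma}

\begin{proof}
We treat the sets $A\subseteq V_1\cup\dots\cup V_i$ by induction on $i$ and, for each $i$, by induction on $|A\cap V_i|$. At each stage the claim is proved for every fixed bound on $|A|$. It is trivial for $A=\emptyset$.

Let $v\in A\cap V_i$ and $A'=A\setminus v$. By construction,
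$$\E_\nu X_A=q_ve^{z\lambda_v}\E_\nu[X_{A'}(1-z)^{Y_v}].$$
On $\{X_{A'}=1\}$, the edges inside $A$ contribute exactly $T'(A)-T'(A')$ to $Y_v$. For the edges with $2\le|e\cap A|\le k-1$, \eqref{hyp} and \eqref{dom2} give $\sum_e\E_\nu[X_{A'}X_{e\setminus v}]=o(p^{|A'|})$. Let $Y^\circ$ be the part of $Y_v$ coming from the edges with $e\cap A=\{v\}$. We have shown that
\begin{equation}\label{step}
\E_\nu X_A=q_ve^{z\lambda_v}(1-z)^{T'(A)-T'(A')}\,\E_\nu[X_{A'}(1-z)^{Y^\circ}]+o(p^{|A|}).
\end{equation}

Expand $\E_\nu[X_{A'}(Y^\circ)_\ell]$ as a sum over $\ell$-tuples of distinct edges. By \eqref{dom2} and Lemma \ref{count}(1) and (3), the tuples which are not clean stars for $A$ contribute $o(p^{|A'|})$. For a clean star, the leaf set $L$ lies below $V_i$ and $T'(A'\cup L)=T'(A')$. The induction hypothesis applies to $A'\cup L$. There are $O(p^{-\ell(k-1)})$ clean stars in $\cE_v^\ell$, and by Lemma \ref{count}(3) the sum of $q_L$ over them is $\lambda_v^\ell+o(1)$. So, for each fixed $\ell\geq0$,
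$$\E_\nu[X_{A'}(Y^\circ)_\ell]=q_{A'}(1-z)^{T'(A')}\lambda_v^\ell+o(p^{|A'|}).$$
We insert this in \eqref{bonf}. The remainder is at most $(C^J/J!+o(1))p^{|A'|}$ and $J$ is arbitrary. Hence
$$\E_\nu[X_{A'}(1-z)^{Y^\circ}]=q_{A'}(1-z)^{T'(A')}e^{-z\lambda_v}+o(p^{|A'|}).$$
Together with \eqref{step}, this completes the induction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{gen}]
Let $q$ attain $\Phi(s)$. Note that $\Phi(s)\le I(0)=Np$. Fix $0<\ep<1/3$ and define $z$ by
$$1-z=\min\{1,(s+\ep Np)/T(q)\},$$
with $z=0$ if $T(q)=0$. Since $T(q)\le CNp$, the number $\log(1-z)$ stays bounded.

Lemma \ref{corr} gives $\E_\nu T'(X)=(1-z)T'(q)+o(Np)$. In $\E_\nu T'(X)^2$, the intersecting pairs of edges contribute $O(Np)$ by \eqref{dom2}. A disjoint pair $e,f$ contributes at most $(1-z)^2q_eq_f+o(p^{2k})$. So the variance of $T'(X)$ is $o((Np)^2)$. Also $\E_\nu[T(X)-T'(X)]\le KNp/M$, with $K=k^2Ce^{kC}$. By the inequalities of Chebyshev and Markov,
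\begin{equation}\label{typ}
\nu(T\le s+3\ep Np)\ge1-\frac K{M\ep}-o(1).
\end{equation}

We next compute the entropy by \eqref{chain}, in which the second term is $O(p^2)$ for each $v$. We have $\E_\nu\pi_v=q_v+o(p)$ and $\pi_v\le e^Cq_v$. These two bounds together imply $(\E_\nu\pi_v-q_v)\log(q_v/p)=o(p)$. Moreover $\sum_vq_v\lambda_v=T'(q)$ and $\sum_v\E_\nu[\pi_vY_v]=\E_\nu T'(X)$. Thus
\begin{align*}
H(\nu\mid P)&=\sum_v\E_\nu\Big[\pi_v\Big(\log\frac{q_v}p+z\lambda_v+Y_v\log(1-z)\Big)-\pi_v+p\Big]+o(Np)\\
&=I(q)+T'(q)\,h(1-z)+o(Np).
\end{align*}
This is at most $\Phi(s)+o(Np)$, because
$$T'(q)h(1-z)\le T(q)h(1-z)=\Pi(T(q),s+\ep Np)\le\Pi(T(q),s).$$
Apply \eqref{ent} with \eqref{typ}, and let $n$ and then $M$ go to infinity. We get
$$-\log P(T\le s+3\ep Np)\le\Phi(s)+o(Np).$$
Lemma \ref{enl} removes the enlargement as $\ep\to0$.
\end{proof}

\section{\bf Examples.}\label{Ex}

\subsection{\bf Arithmetic progressions.}
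Let $V=\{1,\dots,n\}$, let $\cE$ consist of the $k$-term progressions, and let $p=cn^{-1/(k-1)}$. Then $\Delta_1=O(n)$, while $\Gamma$ and the $\Delta_j$, $j\ge2$, are bounded. So for every $c>0$, the probability that a $p$-random set contains no such progression is $\exp(-\min_q\{I(q)+T(q)\}+o(np))$.

\subsection{\bf Subgraph counts.}
Let $F$ be a graph with $v$ vertices, $k$ edges and minimum degree at least $2$. We assume that $F$ is strictly $2$-balanced: every proper subgraph with $v'\ge3$ vertices and $j$ edges satisfies $\frac{j-1}{v'-2}<\frac{k-1}{v-2}$. Cliques and cycles are examples. Let $T_F$ be the number of copies of $F$ in $G(n,p)$, where
$$p\sim c\,n^{-(v-2)/(k-1)},\qquad\text{and put}\quad\gamma=2c^{k-1}/|\mathrm{Aut}(F)| .$$

A \emph{kernel} is a symmetric integrable function on $[0,1]^2$, and a \emph{graphon} is a kernel with values in $[0,1]$. The cut norm is $\|W\|_\square=\sup_{A,B}|\int_{A\times B}W|$. The cut distance $\delta_\square$ is obtained by minimizing over measure preserving relabellings. We put $t(F,W)=\int\prod_{ij\in F}W(x_i,x_j)\,dx$. For a vector $x$ indexed by the edges of $K_n$, let $W_x$ be the step kernel with values $x_{ab}$, equal to $0$ on the diagonal blocks.

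We use two known facts (see \cite{LS,Lo}). The space of graphons, with points at distance zero identified, is compact for $\delta_\square$. The map $t(F,\cdot)$ is continuous on it. Next, $\int h(W)$ is the supremum over bounded $f$ of the cut norm continuous functionals $\int(fW-e^f+1)$. Hence, for $\eta\in[0,1]$,
$$\mathcal I_\eta(W)=\int h(W)+\gamma\,\Pi(t(F,W),\eta)$$
is lower semicontinuous. Its set $\mathcal M_\eta$ of minimizers among graphons is non empty and compact.

\begin{theorem}\label{graph}
For all $c>0$ and $\eta\in[0,1]$,
$$\lim_{n\to\infty}\frac{-\log\P(T_F\le\eta\,\E T_F)}{\binom n2p}=\min_W\mathcal I_\eta(W).$$
If $X$ is the vector of edge indicators of $G(n,p)$ conditioned on this event, then $\delta_\square(W_X/p,\mathcal M_\eta)\to0$ in probability.
\end{theorem}

\begin{proof}
Let $V$ be the edge set of $K_n$ and $\cE$ the set of copies of $F$. Then $\Delta_1=O(n^{v-2})$. A subgraph of $F$ with $j\in[2,k-1]$ edges, spanning $v'$ vertices, contributes $O(n^{v-v'}p^{k-j})=O(n^{2-v'}p^{1-j})$ to $\delta_j$. This is $o(1)$ by strict balance. Deleting an edge of $F$ leaves no isolated vertex, so $\Gamma=O(n^{v-3})$. Finally $k\ge v$, so $np\to\infty$. Thus \eqref{hyp} holds.

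Let $s=\eta\,\E T_F$. Uniformly in $q\in[0,p]^V$,
$$\frac{I(q)+\Pi(T(q),s)}{Np}=\mathcal I_\eta(W_q/p)+o(1).$$
Every graphon is an $L^1$ limit of graphons of the form $W_q/p$, and $\mathcal I_\eta$ is continuous in $L^1$. The first claim thus follows from Theorem \ref{gen}.

For the second one, we compare this limit with Proposition \ref{upper}:
$$\E\,\mathcal I_\eta(W_Q/p)\le\min\mathcal I_\eta+\ep_M+o(1).$$
By compactness, $\mathcal I_\eta-\min\mathcal I_\eta$ is bounded away from $0$ outside any neighbourhood of $\mathcal M_\eta$. So $\delta_\square(W_Q/p,\mathcal M_\eta)\to0$ in probability as $n$ and then $M$ go to infinity.

It remains to compare $X$ with $Q$. Write $\|x\|=n^2\|W_x\|_\square$, which is a maximum over $4^n$ pairs of vertex sets. The vector $\hat X=M^2X\one_{R_1}$ is $\cG$-measurable. Given $X$, each of the $4^n$ sums in $\|\hat X-X\|$ has at most $\sum_uX_u$ non zero terms. These are independent, centred and bounded by $2M^2$. Hoeffding's inequality gives
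$$\E\|\hat X-X\|=O(M^2\sqrt{nNp})=o(Np).$$
By Jensen's inequality the same bound holds for $\E\|\hat X-\E[X\mid\cG]\|$. Finally $\E[X\mid\cG]$ and $Q$ differ only on $S$, so $\E\|\E[X\mid\cG]-Q\|\le4Np/M$. Altogether $\E\|W_X/p-W_Q/p\|_\square\le2/M+o(1)$.
\end{proof}

\begin{example}
Suppose that $t(F,W)\ge(\int W)^k$ for all graphons (Sidorenko's inequality), as is the case for even cycles. By Jensen's inequality the minimizers are then constant for every $c$. For instance, for all $c>0$,
$$\lim_{n\to\infty}\frac{-\log\P(G(n,cn^{-2/3})\text{ has no }C_4)}{n^{4/3}}=\min_{0\le x\le1}\Big\{\frac c2h(x)+\frac{c^4x^4}8\Big\}.$$
\end{example}

\section{\bf A solvable case: triangle-free graphs.}\label{Tri}

We now take $F=K_3$, $\eta=0$ and $p\sim c/\sqrt n$. Write $w=cW$ and $t(w)=t(K_3,w)$. Theorem \ref{graph} says that $-n^{-3/2}\log\P(T_F=0)$ converges to
$$\varphi(c)=\frac c2+\frac12\min_wJ(w),\qquad J(w)=\int\Big(w\log\frac wc-w\Big)+\frac{t(w)}3 .$$
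Truncation at $c$ does not increase $J$. So the minimum is the same over kernels with values in $[0,c]$ and over all bounded non negative kernels.

\subsection{Statement of the results}
For $m>0$ and $0\le y<1$, split $[0,1]$ into two halves. Let $w_{m,y}$ equal $m(1-y)$ within the halves and $m(1+y)$ between them. Then
\begin{equation}\label{two}
J(w_{m,y})=m\log\frac mc-m+m\Lambda(y)+\frac{m^3}3(1-y^3),
\end{equation}
where
$$\Lambda(y)=\frac{(1+y)\log(1+y)+(1-y)\log(1-y)}2=\sum_{j\ge1}\frac{y^{2j}}{2j(2j-1)} .$$

\begin{proposition}\label{bip}
For every $c>0$, each minimizer of $J$ is, up to relabelling, of the form $w_{m,y}$.
\end{proposition}

This proves \eqref{main}. To make the minimum explicit, set for $\theta>0$
$$\kappa(\theta)=\frac{\sqrt\theta\,\exp(\theta\coth^2\theta)}{\sinh\theta}.$$

\begin{theorem}\label{tri}
There is a constant $c^*\in(0,\infty)$ with the following properties. For $c<c^*$, let $y=0$ and let $m$ solve $me^{m^2}=c$. For $c>c^*$, let $y=\tanh\theta$ and $m=\sqrt\theta\coth\theta$, where $\theta$ is the largest solution of $\kappa(\theta)=c$.
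\begin{enumerate}
\item We have
$$\lim_{n\to\infty}\frac{-\log\P(G(n,c/\sqrt n)\text{ is triangle-free})}{n^{3/2}}=\varphi(c)=\frac c2-\frac m2-\frac{m^3(1-y^3)}3 .$$
The constant $c^*$ is the only $c$ at which the two choices of $(m,y)$ give the same value, and this value is $\varphi(c^*)$.
\item For $c\ne c^*$, conditionally on being triangle-free, $\delta_\square(\sqrt n\,W_X,w_{m,y})\to0$ in probability.
\item The function $\varphi$ is analytic on $(0,c^*)$ and on $(c^*,\infty)$, and $\varphi'$ has a jump at $c^*$.
\end{enumerate}
\end{theorem}

\begin{remark}
Below $c^*$ the formula is the one found in \cite{JPPS1} for small $c$. A numerical evaluation, which is not used in the proofs, gives $c^*\approx4.34$. At $c^*$ the number of edges of the conditioned graph jumps from about $0.58\,n^{3/2}$ to about $1.08\,n^{3/2}$. The proportion $(1+y)/2$ of edges in a maximum cut jumps from $1/2$ to about $0.9999$.
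\end{remark}

\begin{remark}
Kernels with two equal blocks also appear in dense lower tail problems, see Zhao \cite{Zh}. Radin and Sadun \cite{RS} proved them optimal at edge density $1/2$, by comparing the entropy with a spectral bound for $t$. We use a comparison of that kind too. The difficulty is that the degrees of a minimizer are not known to be constant. We handle it by varying the measure on the vertices, in the spirit of Motzkin and Straus \cite{MS}. This step uses that $J$ is affine in $t(w)$, and we do not determine the minimizers of $\mathcal I_\eta$ for $\eta>0$.
\end{remark}

\subsection{Proofs}
Let $w$ be a minimizer of $J$. Put $m=\int w$, $d(x)=\int w(x,x')\,dx'$ and $t=t(w)$. We also regard $w$ as an operator on $L^2[0,1]$.

\begin{lemma}\label{var}
Almost everywhere $ce^{-c^2}\le w\le c$ and $d\le2m$. The kernel $d(x)d(x')/m-w(x,x')$ is positive semidefinite.
\end{lemma}

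\begin{proof}
Let $f(u)=u\log(u/c)-u$, $K(x,x')=\int w(x,x'')w(x',x'')\,dx''$ and $\tilde w=ce^{-K}$. By convexity of $f$,
$$J((1-\ep)w+\ep\tilde w)-J(w)\le\ep\int\big[f(\tilde w)+K\tilde w-f(w)-Kw\big]+O(\ep^2).$$
The function $u\mapsto f(u)+Ku$ has its unique minimum at $\tilde w$. Hence $w=ce^{-K}$ a.e., which gives the bounds on $w$. It also gives $f(w)=-wK-w$ and $J(w)=-m-2t/3$.

Let $g$ be bounded with $\int g=0$. Replace Lebesgue measure by $(1+\ep g)dx$ in the definition of $J(w)$. After a change of variables this is the value of $J$ at another kernel, so it is minimal at $\ep=0$. Put $t_x=\int(wK)(x,x')\,dx'$. The coefficient of $\ep$ is $-\int g(x)(2d(x)+t_x)\,dx$. The coefficient of $\ep^2$ is
$$\iint(f(w)+wK)(x,x')\,g(x)g(x')=-\langle g,wg\rangle .$$
Therefore
\begin{equation}\label{cnd}
2d(x)+t_x=2m+t\ \text{ a.e.},\qquad\text{and}\qquad\langle g,wg\rangle\le0\ \text{ whenever }\textstyle\int g=0 .
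\end{equation}
For an arbitrary bounded $g$, let $g_0=g-\langle g,d\rangle/m$ and $a=\int g_0$. Since $\langle g_0,w1\rangle=0$,
$$\langle g,wg\rangle-\langle g,d\rangle^2/m=\langle g_0,wg_0\rangle=\langle g_0-a,w(g_0-a)\rangle-a^2m\le0 .$$
This is the last claim.

Finally let $\ell=\log(c/m)\ge0$. By Jensen's inequality, $t=\int w\log(c/w)\le m\ell$. Comparison with the balanced bipartite kernel of height $c$ gives $J(w)\le-c/2$, so $e^{-\ell}(1+2\ell/3)\ge1/2$. This forces $\ell\le2$. Hence $t\le2m$, and $d\le2m$ by \eqref{cnd}.
\end{proof}

We shall need one inequality between real numbers.

\begin{lemma}\label{real}
Let $0<y<1$, $A=\operatorname{artanh}y$ and $G(\zeta)=2\Lambda(\sqrt{y\zeta})-2\Lambda(y)$. For $0\le\zeta\le1$ and $0<\rho\le2$,
$$\rho\,G(\zeta)+2h(\rho)+(1-y^2)(\rho-1)^2\ge A\rho^2(\zeta-y).$$
\end{lemma}

\begin{proof}
We have $G'(\zeta)=y\psi(y\zeta)$, where $\psi(x)=\sum_{i\ge0}x^i/(2i+1)$. So $G$ is increasing and convex, with $G(y)=0$ and $G'(y)=A$. Comparing Taylor coefficients, we find for $0\le x<1$
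\begin{equation}\label{psi}
\psi(x)\le(1-x)^{-1/3},\q\psi'(x)\ge\frac1{15}\Big(\frac6{1-x}-1\Big).
\end{equation}
Put $\delta=\zeta-y$, $u=\rho-1$, $\lambda=2-y^2$ and $B=G(\zeta)-A\delta\ge0$. The claim reads
\begin{equation}\label{goal}
B+\frac{2h(\rho)+(\lambda-1)u^2}\rho\ge A\delta u .
\end{equation}
It is obvious if $\delta u\le0$. Two cases remain.

\smallskip
\emph{The case $\delta<0$, $u<0$.} Let $Z$ have density $2(x-\zeta)/\delta^2$ on $[\zeta,y]$, and let $\chi=\E(1-yZ)^{-1}\ge1$. Taylor's formula and \eqref{psi} give
$$B=\tfrac12\delta^2y^2\,\E\psi'(yZ)\ge\delta^2y^2(6\chi-1)/30 .$$
Since $Z$ stochastically dominates the uniform law on $[\zeta,y]$,
$$|G(\zeta)|\le|\delta|\,y\,\E\psi(yZ)\le|\delta|\,y\,\chi^{1/3}.$$
By Jensen's inequality $1/\chi\le1-y\E Z\le1-2y^2/3$, so that $\lambda\ge(\chi+3)/(2\chi)$. Hence
$$\frac{4\lambda B}{\delta^2y^2}\ge\frac{(\chi+3)(6\chi-1)}{15\chi}\ge\frac{3\chi+3\chi+14}{15}\ge\frac{(126\chi^2)^{1/3}}5\ge\chi^{2/3}.$$
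Thus $G(\zeta)^2\le4\lambda B$. Now $2h(\rho)\ge u^2$ for $\rho\le1$, and $A|\delta|=B+|G(\zeta)|$. The difference of the two sides of \eqref{goal} is therefore at least
$$\rho B+\lambda u^2/\rho-|u|\,|G(\zeta)|\ge|u|\big(2\sqrt{\lambda B}-|G(\zeta)|\big)\ge0 .$$

\emph{The case $\delta>0$, $0<u\le1$.} Put $x=A\delta$ and $\chi=(1-y^2)^{-1}$, so that $\lambda=1+1/\chi$. As $G''$ is increasing, $B\ge x^2\psi'(y^2)/(2\psi(y^2)^2)$. By \eqref{psi},
$$\frac{4\lambda B}{x^2}\ge\frac{2(1+1/\chi)(6\chi-1)}{15\chi^{2/3}}\ge\frac{2(3\chi+3\chi+4)}{15\chi^{2/3}}\ge\frac25\,36^{1/3}>1.3 .$$
So $B\ge B_0:=1.3\,x^2/(4\lambda)$. Since $A\le y(1-y^2)^{-1/2}$, we also have
$$x\le A(1-y)\le\frac y{1+y}\sqrt{1-y^2}\le\frac{\sqrt{\lambda-1}}2\le\frac\lambda4 .$$
Recall the inequality $2h(1+u)\ge u^2/(1+u/3)$ from the proof of Bernstein's inequality. Since $(1+u)(1+u/3)\le1+5u/3$, the left side of \eqref{goal} is at least
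\begin{align*}
B_0\Big(1+\frac{5u}3\Big)+\frac{\lambda u^2}{1+5u/3}-\frac{5u}3B_0&\ge2u\sqrt{\lambda B_0}-\frac{5u}3B_0\\
&\ge xu\Big(\sqrt{1.3}-\frac53\cdot\frac{1.3}{16}\Big).
\end{align*}
The last factor exceeds $1.14-0.14=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bip}]
Let $\rho=d/m$. Then $\int\rho=1$, $\rho\le2$, and $\rho$ is bounded away from $0$. Write
$$w(x,x')=m\rho(x)\rho(x')(1-R(x,x')).$$
By Lemma \ref{var}, $R$ is bounded and positive semidefinite, and $R\le1-\ep$ for some $\ep>0$.

Let $R=\sum_i\mu_i\phi_i\otimes\phi_i$ be its spectral expansion, and put $\xi(x)=(\sqrt{\mu_i}\phi_i(x))_i$. For an interval $O$, the sum $\sum_i\mu_i(|O|^{-1}\int_O\phi_i)^2$ is the average of $R$ on $O^2$. Lebesgue's differentiation theorem and Fatou's lemma then give $|\xi|^2\le1-\ep$ a.e. So $R(x,x')=\langle\xi(x),\xi(x')\rangle$ a.e. Since $\int w=m$, we have $\int\rho\,\xi=0$. Define
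$$\alpha=\int\rho^2\ge1,\quad b=\int\rho^2\xi,\quad\Sigma=\int\rho^2\,\xi\otimes\xi,\quad y=\frac{(\Tr\Sigma^3)^{1/3}}\alpha .$$
Then $\Tr\Sigma<\alpha$, so $0\le y<1$. We finally put $\tau=t/m^3$ and $E=\int(w/m)\log(w/m)\ge0$, so that
\begin{equation}\label{JE}
J(w)=m\log\frac mc-m+m\Big(E+\frac{m^2}3\tau\Big).
\end{equation}

\emph{Step 1: $\tau\ge\alpha^2(1-y^3)$.} Expanding the product in $t(w)$ gives
$$\tau=\alpha^3-\Tr\Sigma^3-3D,\qquad D=\langle b,(\alpha-\Sigma)b\rangle\ge0 .$$
As $b=\int(\rho-1)\rho\,\xi$, the Cauchy--Schwarz inequality gives $\langle b,e\rangle^2\le(\alpha-1)\langle e,\Sigma e\rangle$ for every vector $e$. With $e=(\alpha-\Sigma)b$ we get
$$D\le(\alpha-1)\sup_\sigma\sigma(\alpha-\sigma),$$
where $\sigma$ runs over the eigenvalues of $\Sigma$. Each of them satisfies
$$\Tr\Sigma^3\le\sigma^3+(\alpha-\sigma)^3=\alpha^3-3\alpha\sigma(\alpha-\sigma).$$
Hence $3D\le(1-1/\alpha)(\alpha^3-\Tr\Sigma^3)$, which proves Step 1.

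\smallskip
\emph{Step 2: $E\ge\Lambda(y)-(1-y^2)(\alpha-1)$.} This is clear if $y=0$, so let $y>0$. Expanding $(1-R)\log(1-R)$ in powers of $R$, and using $\int\rho\,\xi=0$, we obtain
\begin{equation}\label{series}
E=2\int h(\rho)+\sum_{j\ge2}\frac1{j(j-1)}\Big|\int\rho\,\xi^{\otimes j}\Big|^2 .
\end{equation}
The positive operator $\Theta=\Sigma^2/(\alpha y)^2$ has Hilbert--Schmidt norm at most $1$, because $(\Tr\Sigma^4)^{1/4}\le(\Tr\Sigma^3)^{1/3}$. So $\zeta=\langle\xi,\Theta\xi\rangle$ takes its values in $[0,1]$. Moreover $\int\rho^2\zeta=\Tr(\Sigma\Theta)=\alpha y$. Pairing with $\Theta^{\otimes j}$ shows that
$$\Big|\int\rho\,\xi^{\otimes2j}\Big|^2\ge\Big(\int\rho\,\zeta^j\Big)^2\ge2y^j\int\rho\,\zeta^j-y^{2j}.$$
Keeping only the even terms in \eqref{series}, we find
$$E\ge\Lambda(y)+\int\big(\rho\,G(\zeta)+2h(\rho)\big).$$
Now integrate Lemma \ref{real}, and use $\int\rho^2(\zeta-y)=0$ and $\int(\rho-1)^2=\alpha-1$.

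\smallskip
\emph{Step 3: conclusion.} For every $s\ge3/2$, Steps 1 and 2 and the bound $1-y^2\le1-y^3$ give
\begin{equation}\label{key}
E+\frac s3\tau\ge\Lambda(y)+\frac s3(1-y^3)+\frac12(\alpha-1)^2(1-y^3).
\end{equation}

Suppose first that $m^2<3/2$. Since $\Lambda(y)\ge y^2/2$, the choice $s=3/2$ gives $E+(\tau-1)/2\ge0$. By \eqref{two} and \eqref{JE},
$$0\ge J(w)-J(w_{m,0})=m\Big(E+\frac{m^2}3(\tau-1)\Big)\ge m\Big(1-\frac{2m^2}3\Big)E .$$
So $E=0$ and $w$ is constant.

Suppose now that $m^2\ge3/2$, and take $s=m^2$ in \eqref{key}. Since $J(w)\le J(w_{m,y})$, we get $\alpha=1$, that is $\rho=1$. Steps 1 and 2 then force $E=\Lambda(y)$. On the other hand $x\mapsto\Lambda(\sqrt x)$ is strictly convex, so by \eqref{series}
$$E\ge\iint\Lambda(|R|)\ge\Lambda(\|R\|_2),\qquad\|R\|_2=(\Tr\Sigma^2)^{1/2}\ge(\Tr\Sigma^3)^{1/3}=y .$$
Equality must hold throughout. Hence $\Sigma$ has rank at most one and $|R|=y$ a.e. Thus $\xi$ takes only the values $\pm\sqrt y\,e$ for some unit vector $e$. Since $\int\xi=0$, $w$ is a relabelling of $w_{m,y}$.
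\end{proof}

\begin{proof}[Proof of Theorem \ref{tri}]
We have to minimize \eqref{two}. For fixed $y\in[0,1)$ it is strictly convex in $m$. Its minimum is attained at the solution $m(y)\le c$ of
\begin{equation}\label{my}
\log m+\Lambda(y)+m^2(1-y^3)=\log c ,
\end{equation}
and equals $g(y)=-m-\frac23m^3(1-y^3)$.

Write $y=\tanh\theta$, so that $\Lambda(y)=\theta y-\log\cosh\theta$. Then $g'(y)=m(\theta-m^2y^2)$. The left side of \eqref{my} increases with $m$, and it equals $\log\kappa(\theta)$ at $m=\sqrt\theta/y$. Therefore, for $y>0$, the derivative $g'(y)$ has the sign of $\kappa(\theta)-c$.

The function $\kappa$ tends to infinity at $0$ and at $\infty$. A computation gives
$$\frac{\sinh^2\theta\tanh\theta}\theta\,(\log\kappa)'=N_1+N_2-2,\quad N_1=\frac{\sinh^2\theta\tanh\theta}{2\theta^2},\quad N_2=\frac{1-e^{-2\theta}}{2\theta}.$$
Here $N_2<1$, $N_1$ is increasing, and $0.9<N_1(3/2)<1$. So $\kappa'<0$ on $(0,3/2]$. For $\theta\ge3/2$ we have
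$$N_1'\ge2N_1(\coth\theta-1/\theta)\ge0.6,\qquad N_2'\ge-1/(2\theta^2)\ge-2/9 .$$
Hence $\kappa'$ has exactly one zero. Let $c_0=\min\kappa$.

If $c\le c_0$, then $g$ is strictly increasing and $y=0$ is the only minimizer. If $c>c_0$, then $g$ has exactly two local minima, at $y=0$ and at the largest root of $\kappa(\theta)=c$. Denote their values by $g_0(c)$ and $g_1(c)$, and the corresponding solutions of \eqref{my} by $m_0(c)$ and $m_1(c)$. By the implicit function theorem, $g_0$ is analytic on $(0,\infty)$ and $g_1$ on $(c_0,\infty)$. Differentiating \eqref{two} at a critical point gives $g_i'(c)=-m_i/c$.

The function $\Xi(x)=x+\frac23x\log(c/x)$ is increasing on $(0,c]$. By \eqref{my}, $-g_0=\Xi(m_0)$ and $-g_1<\Xi(m_1)$. So at any zero of $g_1-g_0$ we have $m_1>m_0$, that is $(g_1-g_0)'<0$. There is thus at most one zero.

The difference $g_1-g_0$ is positive near $c_0$, since $g$ is strictly increasing for $c=c_0$. It is negative for large $c$, since $\min J\le-c/2$ while $g_0=O((\log c)^{3/2})$. So it has exactly one zero $c^*$, and $g_1'(c^*)<g_0'(c^*)$.

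This proves (1) and (3). For $c\ne c^*$ the minimizer of $J$ is unique up to relabelling, so (2) follows from Theorem \ref{graph}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMS} J. Balogh, R. Morris and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{CG} P. Cattiaux and N. Gozlan. Deviations bounds and conditional principles for thin sets. arXiv preprint, October 2005.
\bibitem{CV} S. Chatterjee and S. R. S. Varadhan. The large deviation principle for the Erd\H os--R\'enyi random graph. \emph{European J. Combin.} 32 (2011).
\bibitem{Cs} I. Csisz\'ar. Sanov property, generalized $I$-projection and a conditional limit theorem. \emph{Ann. Probab.} 12 (1984).
\bibitem{EKR} P. Erd\H os, D. J. Kleitman and B. L. Rothschild. Asymptotic enumeration of $K_n$-free graphs. \emph{Atti dei Convegni Lincei} 17 (1976).
\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski. An exponential bound for the probability of nonexistence of a specified subgraph in a random graph. In \emph{Random Graphs '87}, Wiley, 1990.
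\bibitem{JPPS1} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin. Lower tails for triangles inside the critical window. Preprint, 2024.
\bibitem{JPPS2} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin. Non-existence probabilities and lower tails in the critical regime via Belief Propagation. Preprint.
\bibitem{Kim} J. H. Kim. The Ramsey number $R(3,t)$ has order of magnitude $t^2/\log t$. \emph{Random Structures Algorithms} 7 (1995).
\bibitem{KS} G. Kozma and W. Samotij. Lower tails via relative entropy. \emph{Ann. Probab.} 51 (2023).
\bibitem{Lo} L. Lov\'asz. \emph{Large Networks and Graph Limits}. Amer. Math. Soc., 2012.
\bibitem{LS} L. Lov\'asz and B. Szegedy. Szemer\'edi's lemma for the analyst. \emph{Geom. Funct. Anal.} 17 (2007).
\bibitem{Lu} T. \L uczak. On triangle-free random graphs. \emph{Random Structures Algorithms} 16 (2000).
\bibitem{MS} T. S. Motzkin and E. G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. \emph{Canad. J. Math.} 17 (1965).
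\bibitem{Ra} J. Radhakrishnan. An entropy proof of Bregman's theorem. \emph{J. Combin. Theory Ser. A} 77 (1997).
\bibitem{RS} C. Radin and L. Sadun. Singularities in the entropy of asymptotically large simple graphs. \emph{J. Stat. Phys.} 158 (2015).
\bibitem{Ro} V. R\"odl. On a packing and covering problem. \emph{European J. Combin.} 6 (1985).
\bibitem{ST} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.} 201 (2015).
\bibitem{Zh} Y. Zhao. On the lower tail variational problem for random graphs. \emph{Combin. Probab. Comput.} 26 (2017).
\end{thebibliography}

\end{document}
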